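\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\T{{\bf T}}
\def\F{{\bf F}_2}
\def\Sg{\Sigma}
\def\Hc{\mathcal H_b^{c}(2n)}
\def\Hs{\mathcal H_b^{s,c}(2n)}
\def\Jb{{}^{\#}\tilde{\mathcal J}_b(\Sigma)}
\def\ii{\sqrt{-1}}

\title{Smith theory of the dual action and multiplicity of brake orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we first show that if a $C^2$ compact strictly convex reversible hypersurface $\Sg\subset\R^{2n}$ carries finitely many brake orbits, then every sublevel set of the dual action is a mod $2$ homology sphere. As an application, with no central symmetry assumed, we find at least $\min\{n,3\}$ brake orbits on every such $\Sg$, and at least $n$ unless some brake orbit has a root of unity of even order as a Floquet multiplier. If $\Sg=-\Sg$ and the number of brake orbits is finite, then at least $n$ of them are symmetric, and the number is exactly $n$ in the nondegenerate case. Finally, for all $n\ge3$ and $s\ge0$ we construct a symmetric strictly convex hypersurface of class $C^{n-1}$ with exactly $n+s$ closed characteristics, all of them brake orbits. This disproves the ``$n$ or infinity'' conjecture of Liu and Zhang for every $n\ge3$.
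\end{abstract}

\section{Introduction}

This paper has two purposes. The first is to bound the number of brake orbits on a convex reversible hypersurface from below without central symmetry, and to sharpen the known bounds when the symmetry is present. The second is to decide which numbers of brake orbits actually occur in the symmetric case.

\subsection{Main results for the brake orbit problem}

Let $n\ge2$, $J=\begin{pmatrix}0&-I\\I&0\end{pmatrix}$ and $N=\begin{pmatrix}-I&0\\0&I\end{pmatrix}$. Let $\Hc$ be the set of compact $C^2$ hypersurfaces $\Sg\subset\R^{2n}$ which bound a convex neighborhood of the origin, have non-vanishing Gaussian curvature, and satisfy $N\Sg=\Sg$. Let $\Hs$ be the subset where also $-\Sg=\Sg$. Write $H=j_\Sg^2$, where $j_\Sg$ is the gauge function of $\Sg$. A {\it closed characteristic} is a periodic solution of
\begin{equation}\label{ham}
\dot x(t)=JH'(x(t)),\qquad x(t)\in\Sg .
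\end{equation}
It is a {\it brake orbit} if $x(-t)=Nx(t)$ after a translation of time. Orbits are counted by their images, and $\Jb$ denotes the number of geometrically distinct brake orbits.

\begin{definition}
The {\it Floquet multipliers} of a brake orbit are the eigenvalues of the linearized flow of \eqref{ham} over its minimal period. The orbit is {\it nondegenerate} if $1$ is a double multiplier and no other root of unity is a multiplier. For $\Sg\in\Hs$, a brake orbit $x$ is {\it symmetric} if $x(\R)=-x(\R)$, and $2\mathfrak A(\Sg)$ is the number of asymmetric ones.
\end{definition}

In 1948 Seifert \cite{Se} found a brake orbit in every analytic potential well homeomorphic to an $n$-ball and conjectured that there are $n$. Giamb\`o, Giannoni and Piccione have given a proof for natural Hamiltonians in the preprint \cite{GGP}. It uses the Jacobi metric and does not apply to general reversible hypersurfaces. On star-shaped reversible hypersurfaces, Rabinowitz \cite{Ra} obtained one brake orbit, and Szulkin \cite{Sz} obtained $n$ under a pinching condition.

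For $\Sg\in\Hs$, Long, Zhang and Zhu \cite{LZZ} proved $\Jb\ge2$. Liu and Zhang \cite{LZ1} proved $\Jb\ge[n/2]+1$, and $\Jb\ge n+\mathfrak A(\Sg)$ if all brake orbits are nondegenerate. The first bound was raised to $[(n+1)/2]+1$ in \cite{ZL} and to $n$ in \cite{LZ2}.

Much less is known without central symmetry. For smooth $\Sg$ and $n=2$, Frauenfelder and Kang \cite{FK} showed that there are two or infinitely many brake orbits. Kim, Kim and Kwon \cite{KKK} stated the bound $n$ for nondegenerate real dynamically convex hypersurfaces. However, P.~Liu and Xie \cite[Section 1.2]{LX} observed that the argument overlooks the chords fixed by time reversal, so that it gives the bound only under central symmetry. To our knowledge, for $n\ge3$ no second brake orbit was known on a general $\Sg\in\Hc$.

Our main results are the following.

\begin{theorem}\label{thmA}
For every $\Sg\in\Hc$ we have
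$$\Jb\ge\min\{n,3\}.$$
If no brake orbit on $\Sg$ has a root of unity of even order as a Floquet multiplier, then
$$\Jb\ge n .$$
\end{theorem}

So the sharp bound $n$ holds on all of $\Hc$ when $n\le3$. In every dimension it holds when the brake orbits are nondegenerate, and the hypothesis also allows arbitrary degeneracy at $1$ and at roots of unity of odd order.

\begin{theorem}\label{thmB}
For every $\Sg\in\Hs$ we have
$$\Jb\ge n+2\mathfrak A(\Sg).$$
If all brake orbits on $\Sg$ are nondegenerate, then $\Jb$ is either $n$ or $+\infty$.
\end{theorem}

Both theorems apply in particular to the compact regular energy surfaces of $\frac12|p|^2+V(q)$ with $V''$ positive definite, the second one when $V$ is even.

Liu and Zhang conjectured in \cite[Conjecture 1.1]{LZ1} that $\Jb\in\{n,+\infty\}$ for all $\Sg\in\Hc$. Theorem \ref{thmB} confirms this in the symmetric nondegenerate case. In general the conjecture is false.

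\begin{theorem}\label{thmC}
Let $n\ge3$ and $s\ge0$ be integers. There is a hypersurface $\Sg\in\Hs$ of class $C^{n-1}$ with exactly $n+s$ geometrically distinct closed characteristics, all of which are symmetric brake orbits. It is $C^\infty$ outside $s$ of these orbits, and it can be taken arbitrarily $C^{n-1}$-close to a round sphere.
\end{theorem}

A round sphere has infinitely many brake orbits, so we obtain

\begin{corollary}
For $n\ge3$, the set of values of $\Jb$ on $\Hs$ is $\{n,n+1,n+2,\dots\}\cup\{+\infty\}$.
\end{corollary}

\begin{remark}
The analogous conjecture for closed characteristics goes back to the theorem of Hofer, Wysocki and Zehnder \cite{HWZ} for $n=2$, and is recorded in \cite{LZ1} for $C^2$ convex hypersurfaces. Theorem \ref{thmC} disproves it in the class $C^k$ whenever $2\le k\le n-1$. The $s$ additional orbits are degenerate. For the positive results on smooth nondegenerate hypersurfaces, see \cite{CGG1,CGG2}.
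\end{remark}

\begin{remark}
Two questions are not settled here. We do not know whether the hypothesis on multipliers can be removed from Theorem \ref{thmA} when $n\ge4$; Remark \ref{obstacle} shows where our argument stops. Nor do we know whether Theorem \ref{thmC} holds for $C^\infty$ hypersurfaces.
\end{remark}

\subsection{The sublevel sets of the dual action}

In Section 2 we use Clarke duality to attach to $\Sg$ an increasing family of sets $X_T$, $T>0$. Their topology changes only when $2T$ is a period of a brake orbit. Theorems \ref{thmA} and \ref{thmB} rest on the following result, where the empty set counts as $S^{-1}$.

\begin{theorem}\label{thmD}
Let $\Sg\in\Hc$ and $\Jb<+\infty$. Then every $X_T$ has the mod $2$ cohomology of a sphere. Moreover, only one brake orbit has the smallest period.
\end{theorem}

This is an analogue for brake orbits of a theorem of \c Cineli, Ginzburg and G\"urel \cite[Theorem C]{CGG1} on filtered symplectic homology. The idea of combining a Smith inequality, a bound on the lifetime of homology classes, and recurrence is theirs, and builds on Shelukhin's work \cite{Sh}. In our setting the first two ingredients have elementary proofs, and no Floer theory is needed.

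\subsection{Sketch of the proofs of Theorems \ref{thmA}--\ref{thmC}}

Let $D(T)-1$ be the dimension of the homology sphere $X_T$. As in the common index jump method of \cite{LZh,LZ1}, we choose a short interval of values of $T$ containing one iterate of each brake orbit. The indices of the shortest orbit show that $D$ increases by $n$ across this interval. It remains to show that one orbit increases $D$ by at most one.

This is the main difficulty. An even iterate gives two critical points, one for each brake point. Both are fixed by time reversal, and their indices may differ. There is no free group action, so Lusternik--Schnirelmann theory is not available. In Lemma \ref{jump} we use localization in equivariant cohomology to compare an even iterate with an odd one, whose two critical points are interchanged.

For Theorem \ref{thmC} we start from a linear flow on $\T^{n-1}\times\R^{n-1}$ and slow it down until it has a rest point on one invariant torus. On that torus we obtain a flow of Stepanoff type (cf.\ \cite{Ox}). On all other tori the flow remains conjugate to the linear one, so no other closed orbit appears.

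Sections 2 and 3 contain the variational set up and the iteration theory. Theorem \ref{thmD} is proved in Section 4, and Theorems \ref{thmA} and \ref{thmB} in Section 5. Sections 6 and 7, which are independent of the others, prove Theorem \ref{thmC}.

\section{Variational set up}

In Sections 2--5 we fix $\Sg\in\Hc$ with $\Jb<+\infty$. Cohomology has coefficients in $\F$. The setting is a version of those in \cite{EH,LZZ}.

The function $H$ and its Fenchel conjugate $H^*$ are $N$-invariant, homogeneous of degree two, $C^{1,1}$ on $\R^{2n}$ and $C^2$ away from $0$. Their gradients are mutually inverse. Fix $\lambda$ with $\lambda^{-1}I\le H''\le\lambda I$. Put $L_0=\{0\}\times\R^n$ and $L_1=\R^n\times\{0\}$.

A {\it chord} of length $T$ is a solution $c:[0,T]\to\Sg$ of \eqref{ham} with $c(0),c(T)\in L_0$. By reflection it extends to a brake orbit of period $2T$. A brake orbit $x$ of minimal period $2\tau$ meets $L_0$ exactly at the times in $\tau\Z$. Hence its chords are
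$$c^m_+(t)=x(t),\qquad c_-^m(t)=x(t+\tau),\qquad 0\le t\le m\tau,\quad m\in\N .$$

Let $\hat E$ be the space of $u\in L^2(\R/2\Z,\R^{2n})$ with $u(-t)=Nu(t)$, with the inner product of $L^2([0,1])$. It is the orthogonal sum of the spaces $e^{k\pi tJ}L_0$, $k\in\Z$. Let $E$ be the subspace of functions of mean zero, and let $\Pi:E\to E$ be the inverse of $-J\frac d{dt}$, which multiplies the $k$-th summand by $1/(k\pi)$. Set
$$A(u)=\tfrac12(\Pi u,u),\qquad \psi_T(u)=\int_0^1H^*(u)\,dt-TA(u),\qquad X_T=\{u\in E\mid\psi_T(u)<0\}.$$
The cones $X_T$ increase with $T$. A point $u$ is critical for $\psi_T$ if and only if $(H^*)'(u)-T\Pi u$ is a constant in $L_0$. Thus the nonzero critical points are the positive multiples of
$$u_c(t)=H'(c(Tt)),\qquad c\ \text{a chord of length }T,$$
and $\psi_T(u_c)=0$. Let $i(c)$ and $\nu(c)$ be the Morse index and nullity of the form
$$q_c(v)=\int_0^1\langle (H^*)''(u_c)v,v\rangle\,dt-T(\Pi v,v),\qquad v\in E .$$
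The kernel is isomorphic to the space of solutions of $\dot y=JH''(c)y$ with $y(0),y(T)\in L_0$. So $1\le\nu(c)\le n$.

The map $\iota_ku(t)=u(kt)$ is an isometry of $E$ onto the space $E^{(k)}$ of $2/k$-periodic elements. It satisfies $\psi_{kT}\circ\iota_k=\psi_T$ and sends $u_{c_\pm^m}$ to $u_{c_\pm^{km}}$. The involution $\sigma u(t)=u(t+1)$ preserves $\psi_T$ and has fixed space $E^{(2)}$. Therefore
$$X_{2T}^\sigma=\iota_2X_T .$$
For even $m$, $\sigma$ fixes both $u_{c_+^m}$ and $u_{c_-^m}$. For odd $m$ it interchanges them.

Let $E_M=\bigoplus_{k=1}^Me^{k\pi tJ}L_0$, let $P_M$ be the orthogonal projection onto it, and let $S$ be its unit sphere.

\begin{lemma}\label{red}
Let $(M+1)\pi>\lambda\bar T$. There is a $\sigma$-invariant function $\varphi$ on an open cone in $E_M\setminus\{0\}$, homogeneous of degree zero and with locally Lipschitz gradient, with the following properties for $T<\bar T$.

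{\rm(i)} The set $S\cap\{\varphi\le T\}$ is compact. The map $u\mapsto P_Mu/\|P_Mu\|$ is an equivariant homotopy equivalence from $X_T$ to $S\cap\{\varphi<T\}$. It remains a homotopy equivalence when rays $\R_+u_c$ of chords of length $T$ and their images $\xi_c$ are added, equivariantly if the added set is invariant.

{\rm(ii)} The critical points of $\varphi|_S$ at level $T$ are these $\xi_c$. Near $\xi_c$ the function $\varphi|_S$ is $C^2$, with Morse index $i(c)$ and nullity $\nu(c)-1$.

{\rm(iii)} At points of $E^{(k)}$ the gradient of $\varphi$ lies in $E^{(k)}$. The function $k^{-1}\varphi\circ\iota_k$ is the one associated with $\bar T/k$ and $[M/k]$.
\end{lemma}

\begin{proof}
For $0\le T\le\bar T$ and $\xi\in E_M$, the function $\psi_T(\xi+\cdot)$ is uniformly convex on the complement $E_M^\perp$ of $E_M$ in $E$. Its minimizer $\eta(T,\xi)$ is locally Lipschitz. Hence $f(T,\xi)=\psi_T(\xi+\eta)$ has the locally Lipschitz derivatives
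$$\nabla_\xi f=P_M\nabla\psi_T(\xi+\eta),\qquad \partial_Tf=-A(\xi+\eta).$$
For $\xi\ne0$ we have $f(0,\xi)>0$, and $\partial_Tf<0$ wherever $f\le0$. On the cone $\{f(\bar T,\cdot)<0\}$ we define $\varphi$ by $f(\varphi(\xi),\xi)=0$. Then $\varphi\le T$ if and only if $f(T,\cdot)\le0$, and likewise with strict inequalities. Moving the $E_M^\perp$-component linearly to $\eta(T,\xi)$ proves (i). Since $f$ is homogeneous of degree two in $\xi$, the critical points are as stated in (ii).

To prove regularity, let $P$ be the projection of $\hat E$ onto $L_0\oplus E_M$. The loop $x=(H^*)'(\xi+\eta)$ is characterized by
$$(I-P)x-T\Pi(I-P)H'(x)+PH'(x)=\xi .$$
The left side is a $C^1$ map of the space of continuous loops in $\hat E$ near any nowhere vanishing loop, in particular near the one given by $c$. Its derivative there is the identity plus a compact operator. If $y$ is in the kernel, then $v=H''(x)y$ lies in $E_M^\perp$ and $q_c(v)=0$, so $v=0$. By the implicit function theorem $x$ is a $C^1$ function of $(T,\xi)$, and so is $u=H'(x)=\xi+\eta$. Thus $\nabla_\xi f=P_M(x-T\Pi u)$ and $\partial_Tf=-A(u)$ are $C^1$. The Hessian of $f$ in $\xi$ at $P_Mu_c$ is $\zeta\mapsto\min_{v\in E_M^\perp}q_c(\zeta+v)$, which has the index and nullity of $q_c$. The Hessian of $\varphi$ is a positive multiple of it, and restriction to $S$ removes the radial null direction.

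Finally, $\nabla\psi_T$ maps $E^{(k)}$ into itself, and $P_M$ preserves $E^{(k)}$. So for $\xi\in E^{(k)}$ the minimizer over $E_M^\perp\cap E^{(k)}$ is $\eta(T,\xi)$. This gives (iii).
\end{proof}

For a chord $c$ of length $T$ define the critical groups
$$C^*(c)=H^*(X_T\cup\R_+u_c,X_T).$$
They are the usual critical groups of the isolated critical point $\xi_c$ of $\varphi|_S$. Let $g_c$ be the Lyapunov--Schmidt reduction of $\varphi$ to the kernel of its Hessian in the chart $\xi_c+\xi_c^\perp$. We use the following standard consequences of the shifting theorem (\cite{GM}; for $C^2$ functions see \cite[Chapter 8]{MW}).

\begin{lemma}\label{shift}
The space $C^*(c)$ is finite dimensional, and $C^{k}(c)$ is the critical group of $g_c$ at $0$ in degree $k-i(c)$. It vanishes unless $i(c)\le k\le i(c)+\nu(c)-1$. It is nonzero for $k=i(c)$ if and only if $0$ is a local minimum of $g_c$, and for $k=i(c)+\nu(c)-1$ if and only if $0$ is a local maximum. In these two cases $\dim C^*(c)=1$.
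\end{lemma}

In these cases we say that $c$ is of {\it minimum type} or of {\it maximum type}. Put
$$K^k(T)=H^k(E,X_T)=\tilde H^{k-1}(X_T),\qquad h(T)=\dim K^*(T),$$
and write $T+$ for $T+\varepsilon$ with $\varepsilon>0$ small. The gradient flow of $\varphi$ shows that $K^*(T)$ is constant between consecutive chord lengths and is left continuous in $T$. It also gives
\begin{equation}\label{split}
H^*(X_{T+},X_T)=\bigoplus_{c\ {\rm of\ length}\ T}C^*(c).
\end{equation}
So $h(T)<+\infty$, and we have the exact sequence
\begin{equation}\label{les}
\cdots\to K^k(T+)\to K^k(T)\xrightarrow{\ \rho\ }\bigoplus_{c\ {\rm of\ length}\ T}C^k(c)\to K^{k+1}(T+)\to\cdots .
\end{equation}

We indicate Borel equivariant cohomology for $\sigma$ by a subscript $\sigma$. It is a module over $\F[w]$, where $\deg w=1$. Restriction to the fixed sets gives $\F[w]$-linear maps
\begin{equation}\label{loc}
K_\sigma^*(2T)\to K^*(T)\otimes\F[w],\qquad C_\sigma^*(c_\pm^{2m})\to C^*(c_\pm^m)\otimes\F[w].
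\end{equation}

\begin{lemma}\label{smith}
{\rm(i)} $h(2T)\ge h(T)$ for all $T>0$.

{\rm(ii)} $\dim C^*(c_+^m)\equiv\dim C^*(c_-^m)\pmod2$ for all $m$.

{\rm(iii)} If $K^*(2T)$ or $C^*(c_\pm^{2m})$ is one dimensional, then its equivariant version is free on one generator, which maps to the generator in ordinary cohomology. The corresponding map in \eqref{loc} is then injective.
\end{lemma}

\begin{proof}
For an involution of a finite dimensional manifold, restriction to the fixed set is an isomorphism of equivariant cohomology in all high degrees \cite[Chapter VII]{Br}. By Lemma \ref{red} and the five lemma, this holds for the pairs $(E,X_{2T})$ and $(X_{2T+},X_{2T})$. The gradient flow is equivariant, so \eqref{split} has an equivariant version, with one summand for each $\sigma$-orbit of chords, compatible with restriction to the fixed set. Hence both maps in \eqref{loc} are isomorphisms in high degrees.

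Let $\mathcal M$ be the source of one of them. By the Gysin sequence, the ordinary cohomology of the pair is an extension of $\ker(w:\mathcal M\to\mathcal M)$ by $\mathcal M/w\mathcal M$. So $\mathcal M$ is finitely generated, say with $a$ free and $b$ torsion cyclic summands, and the ordinary cohomology has dimension $a+2b$. The number $a$ is the dimension of the cohomology of the fixed pair. This proves (i) and (iii), and shows that $\dim C^*(c_\pm^{2m})\equiv\dim C^*(c_\pm^m)\pmod 2$. For odd $m$, $\sigma$ gives $C^*(c_+^m)\cong C^*(c_-^m)$, and (ii) follows.
\end{proof}

\section{Iteration of indices and critical groups}

Let $x$ be a brake orbit of minimal period $2\tau$, and let $\gamma$ be the linearized flow along $x$. The pair $(i(c),\nu(c))$ is the $L_0$-index pair of the linearized flow along $c$; see \cite[Lemma 8.3]{LZZ} and \cite[Section 6]{LZ1}. Let $(i_\omega,\nu_\omega)$, $|\omega|=1$, be Long's $\omega$-index pair of $\gamma|_{[0,2\tau]}$ \cite{Lo}. It is unchanged by a time translation of $x$, and $i_\omega$ is locally constant away from the Floquet multipliers. The Bott-type formula of Liu and Zhang \cite[Theorem 1.3]{LZ1} states that
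\begin{equation}\label{bott}
i(c_\pm^m)=i(c_\pm^{e})+\sum_{0<l<m/2}i_{\exp(2\pi\ii\,l/m)},\qquad e=\begin{cases}1,&m\text{ odd},\\2,&m\text{ even},\end{cases}
\end{equation}
and that the same holds with $\nu$ in place of $i$. Hence $\hat i=\lim_m i(c_\pm^m)/m$ exists and is independent of the sign. Moreover:
\begin{equation}\label{diff}
\begin{array}{c}
i(c_+^m)-i(c_-^m)\ \text{ and }\ \nu(c_+^m)-\nu(c_-^m)\ \text{ vanish for odd }m,\\
\text{and each takes the same value for all even }m.
\end{array}
\end{equation}

Convexity gives $i_1\ge n$ (\cite[Theorem 2.4 and Proposition 4.2]{LZ1}). The matrix $\gamma(2\tau)$ is the identity on the symplectic plane spanned by $x(0)$ and $\dot x(0)$. Splitting numbers are additive and nonnegative, and $S^+_{I_2}(1)=1$ (\cite[Chapter 9]{Lo}). Therefore
\begin{equation}\label{dc}
\lim_{\theta\to0+}i_{\exp(\ii\,\theta)}=i_1+S^+_{\gamma(2\tau)}(1)\ge n+1 .
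\end{equation}

\begin{lemma}\label{mean}
For all $m\in\N$ we have $m\hat i-n\le i(c_\pm^m)$ and $i(c_\pm^m)+\nu(c_\pm^m)\le m\hat i$.
\end{lemma}

\begin{proof}
After rescaling, the form of a chord $c$ of length $T$ is
$$\int_0^T\big(\langle H''(c)^{-1}v,v\rangle-\langle y,v\rangle\big)dt\qquad\text{on}\qquad\Big\{v\in L^2([0,T])\ \Big|\ \int_0^Tv\,dt\in L_1\Big\}.$$
Here $y$ is any solution of $-J\dot y=v$ with $y(0)\in L_0$. For $c=c_\pm^{km}$, divide $[0,km\tau]$ into $k$ equal intervals and require the integral of $v$ over each to lie in $L_1$. This defines a subspace of codimension $(k-1)n$. On it the form is the orthogonal sum of $k$ forms, and successive reflections identify each of them with that of $c_\pm^m$. Thus
$$k(i+\nu)(c_\pm^m)\le(i+\nu)(c_\pm^{km}),\qquad i(c_\pm^{km})\le k\,i(c_\pm^m)+(k-1)n .$$
Divide by $k$ and let $k\to\infty$.
\end{proof}

The next lemma is the iteration argument of Gromoll and Meyer, adapted to chords.

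\begin{lemma}\label{iter}
Let $k,m\in\N$.

{\rm(i)} If $c_\pm^{km}$ is of minimum or of maximum type, then so is $c_\pm^m$, respectively.

{\rm(ii)} Suppose that every multiplier $\omega$ of $x$ with $\omega^{km}=1$ satisfies $\omega^m=1$. Then
$$C^{*+i(c_\pm^{km})}(c_\pm^{km})\cong C^{*+i(c_\pm^m)}(c_\pm^m).$$
\end{lemma}

\begin{proof}
By Lemma \ref{red}(iii), the Hessian of $\varphi$ at $\xi_{c_\pm^{km}}$ preserves $E_M\cap E^{(k)}$. A solution of the Lyapunov--Schmidt equation for $\varphi|_{E^{(k)}}$ therefore solves the equation for $\varphi$. Hence $k\,g_{c_\pm^m}$ is the restriction of $g_{c_\pm^{km}}$ to the part of the kernel lying in $E^{(k)}$. This gives (i). Under the hypothesis of (ii), every $2km\tau$-periodic solution of the linearized system is $2m\tau$-periodic. So the whole kernel lies in $E^{(k)}$, and Lemma \ref{shift} applies.
\end{proof}

For large $T$ the set $X_T$ is nonempty, so $\varphi$ has a minimum and a brake orbit exists. Let $x_1,\dots,x_r$ be the geometrically distinct brake orbits, with minimal periods $2\tau_1\le\dots\le2\tau_r$, chords $c_{j,\pm}^m$ and mean indices $\hat i_j$. Then $\min\varphi=\tau_1$. Fix an even integer $Q$ divisible by the order of every root of unity which is a multiplier of some $x_j$.

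\begin{lemma}\label{rec}
For every $\delta>0$ there is an infinite set of integers $m_1\in Q\N$, with bounded gaps, for which there are $m_2,\dots,m_r\in Q\N$ with
\begin{equation}\label{event}
|m_j\tau_j-m_1\tau_1|<\delta\quad(1\le j\le r),\qquad i(c_{1,\pm}^{m_1+1})-i(c_{1,\pm}^{m_1-1})\ge n+1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\theta_1<\dots<\theta_p<\pi$ be the arguments of the multipliers of $x_1$ on the open upper half circle. The return times of a torus translation to a neighborhood of $0$ have bounded gaps. So do the large $m\in Q\N$ for which all $m\tau_1/(Q\tau_j)$ and all $m\theta_s/2\pi$ are within a prescribed small distance of integers. This gives the first condition with $m_1=m$.

Let $n_s$ be the integer nearest to $m\theta_s/2\pi$. If the distance is small enough, then
$$n_s-1<\frac{(m-1)\theta_s}{2\pi}<n_s<\frac{(m+1)\theta_s}{2\pi}<n_s+1 .$$
Compare the angles $2\pi l/(m+1)$ and $2\pi l/(m-1)$ in $(0,\pi)$. None of them equals any $\theta_s$. Below $\theta_s$ there are $n_s$ of the first kind and $n_s-1$ of the second, and in total there are $m/2$ and $m/2-1$. So among the intervals into which the $\theta_s$ divide $(0,\pi)$, the first contains one more angle of the first kind, and the others contain equally many. By \eqref{bott}, the difference of the two indices is the limit in \eqref{dc}.
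\end{proof}

\section{Proof of Theorem \ref{thmD}}

We first show that cohomology classes have a short life.

\begin{lemma}\label{vanish}
If $T'>T+\tau_1$, then the map $K^*(T')\to K^*(T)$ is zero.
\end{lemma}

\begin{proof}
Identify $E$ with $\{u\in L^2([0,1])\mid\int_0^1u\,dt\in L_1\}$. For an interval $I\subset[0,1]$ of length $\ell$, let $u_I$ be $u$ reparametrized affinely onto $I$ and extended by zero. Then $\psi_{T'}(u_I)=\ell\,\psi_{\ell T'}(u)$. Since $L_0\perp L_1$, the functional $\psi_{T'}$ is additive on sums of such functions with non-overlapping intervals.

Put $\ell_0=T/T'$ and choose $v\in X_{T'-T}$, which is nonempty. For $u\in X_T$, first follow $u_{[0,\ell]}$ as $\ell$ decreases from $1$ to $\ell_0$. Then follow $(1-s)u_{[0,\ell_0]}+s\,v_{[\ell_0,1]}$ for $0\le s\le1$. Both homotopies stay in $X_{T'}$. So $X_{T'}$ is nonempty and the inclusion $X_T\to X_{T'}$ is null-homotopic.
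\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\mu$ be the number of $j$ with $\tau_j=\tau_1$. The $2\mu$ chords of length $\tau_1$ give the global minima of $\varphi$. Their critical groups are $\F$ in degree $0$. As $X_{\tau_1}$ is empty, \eqref{les} gives
\begin{equation}\label{first}
h(\tau_1+)=2\mu-1 .
\end{equation}

Choose $\delta>0$ with $3\delta$ smaller than $\tau_1$ and than every positive difference $\tau_j-\tau_1$. For $m_1$ as in Lemma \ref{rec} put
$$T_1=m_1\tau_1+\delta,\qquad T_2=T_1+\tau_1+\delta .$$
The only chords with length in $[T_1,T_2]$ are the $2\mu$ chords $c_{j,\pm}^{m_1+1}$ with $\tau_j=\tau_1$. Since $m_1+1$ is prime to $Q$, Lemma \ref{iter}(ii) shows that each has one dimensional critical groups. By Lemma \ref{vanish} and the exact sequence of the triple $(E,X_{T_2},X_{T_1})$,
\begin{equation}\label{sum}
h(T_1)+h(T_2)=2\mu .
\end{equation}

Any value $s$ of $h$ is taken on some open interval $I$. By Lemma \ref{smith}(i), $h\ge s$ on $2^kI$ for all $k$. For large $k$ this interval contains one of the intervals $[T_1,T_2]$, because the $m_1$ have bounded gaps. Then \eqref{sum} gives $s\le\mu$. By \eqref{first} we get $\mu=1$, and so $h\le1$ everywhere. On the other hand $h(T)\ge h(2^{-k}T)=1$ for large $k$.
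\end{proof}

Let $D(T)$ be the degree in which $K^*(T)$ is nonzero. Call $(j,m)$ {\it visible} if $C^*(c_{j,+}^m)\oplus C^*(c_{j,-}^m)\ne0$. If no visible pair has $m\tau_j=T$, then $D(T+)=D(T)$. Otherwise the map $K^*(T+)\to K^*(T)$ is not an isomorphism, hence is zero, and the direct sum in \eqref{les} has dimension two. By Lemma \ref{smith}(ii) each visible pair contributes at least two to this dimension. We have proved

\begin{lemma}\label{vis}
If $(j,m)$ is visible and $T=m\tau_j$, then no other visible pair has length $T$. The map $\rho$ in \eqref{les} is injective, and $C^*(c_{j,+}^m)\oplus C^*(c_{j,-}^m)$ has a basis of two elements, of degrees $D(T)$ and $D(T+)-1$.
\end{lemma}

If the two degrees are equal, then $D$ jumps by one. If they differ, we need to know which of them is $D(T)$.

\begin{lemma}\label{jump}
Let $x$ be a brake orbit of minimal period $2\tau$, and let $m=2^sq$ with $q$ odd. Suppose that for each $m'\in\{q,2q,\dots,2^sq\}$ both spaces $C^*(c_\pm^{m'})$ are one dimensional, of degrees $k_\pm(m')$, and that $k_+(m')\ge k_-(m')$. Then
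$$D(m\tau+)-D(m\tau)\le1 .$$
\end{lemma}

\begin{proof}
We show by induction that, for each such $m'$, the component
$$\rho_+:K^*(m'\tau)\to C^*(c_+^{m'})$$
of $\rho$ is nonzero. For $m'=m$ this gives $D(m\tau)=k_+(m)$ and $D(m\tau+)=k_-(m)+1$, which proves the lemma.

For $m'=q$, the involution $\sigma$ acts trivially on $K^*(q\tau)\cong\F$ and interchanges the two summands. As $\rho$ is injective and commutes with $\sigma$, both of its components are nonzero.

Let $m'=2m''$ and $T=m'\tau$, and assume the claim for $m''$. Consider the commutative diagram
$$\begin{array}{ccc}
K_\sigma^*(T)&\longrightarrow&C_\sigma^*(c_+^{m'})\\[2pt]
\downarrow&&\downarrow\\[2pt]
K^*(T/2)\otimes\F[w]&\longrightarrow&C^*(c_+^{m''})\otimes\F[w].
\end{array}$$
The left arrow is injective by Lemma \ref{smith}(iii), and the bottom arrow by induction. So the top arrow is injective. Its source and target are free on generators of degrees $D(T)$ and $k_+(m')$, whence $D(T)\ge k_+(m')$. By Lemma \ref{vis}, $D(T)$ is one of the numbers $k_\pm(m')$. Thus $D(T)=k_+(m')$, and the top arrow sends generator to generator. Passing to ordinary cohomology gives $\rho_+\ne0$.
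\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

There is nothing to prove if $\Jb=+\infty$, so we keep the assumptions and notation above. Let $\mathcal V$ be the set of $j$ such that $(j,Q)$ is visible. By Lemma \ref{iter}(ii), for $m\in Q\N$ the pair $(j,m)$ is visible if and only if $j\in\mathcal V$. Also $(1,m)$ is visible whenever $m$ is prime to $Q$, and then both critical groups are $\F$ in degree $i(c_{1,\pm}^m)$.

\medskip\noindent{\it Step 1. The mean indices.} Put $\kappa=\hat i_1/\tau_1$. If $(j,m)$ is visible, Lemmas \ref{shift}, \ref{mean} and \ref{vis} show that $D(m\tau_j)$ and $D(m\tau_j+)-1$ lie in $[m\hat i_j-n,\,m\hat i_j-1]$. So the jumps of $D$ are bounded, and $|D(T)-D(T')|\le C(1+|T-T'|)$ for some constant $C$. The visible iterates of $x_1$ then give $D(T)/T\to\kappa$. Those of $x_j$ give
\begin{equation}\label{ratio}
\hat i_j=\kappa\tau_j\qquad(j\in\mathcal V).
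\end{equation}

\medskip\noindent{\it Step 2. The total jump.} By Theorem \ref{thmD}, $\tau_1<\tau_j$ for $j\ge2$. Choose $\delta>0$ smaller than $\tau_1$ and all these differences, with $2\kappa\delta<1$. Take $m_1,\dots,m_r$ as in Lemma \ref{rec}, and put
$$T_j=m_j\tau_j,\qquad \Delta_j=D(T_j+)-D(T_j)\qquad(j\in\mathcal V).$$
These $T_j$ are distinct by Lemma \ref{vis}. The only chord lengths strictly between $(m_1-1)\tau_1$ and $(m_1+1)\tau_1$ are the numbers $m_j\tau_j$. By Lemma \ref{vis},
$$D((m_1-1)\tau_1+)=i(c_{1,\pm}^{m_1-1})+1,\qquad D((m_1+1)\tau_1)=i(c_{1,\pm}^{m_1+1}).$$
Hence \eqref{event} yields $\sum_{j\in\mathcal V}\Delta_j\ge n$.

Let $T_a$ be the least and $T_b$ the greatest of the $T_j$, $j\in\mathcal V$. By Lemma \ref{vis} there are a chord $c$ of $x_a$ of length $T_a$ with $C^{D(T_a)}(c)\ne0$, and a chord $c'$ of $x_b$ of length $T_b$ with $C^{D(T_b+)-1}(c')\ne0$. Lemmas \ref{shift} and \ref{mean} and \eqref{ratio} give
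$$\kappa T_a-n\le i(c)\le D(T_a)\le D(T_b+)-n\le(i+\nu)(c')-n\le\kappa T_b-n .$$
The two ends differ by less than one, so the four integers in between are equal. Therefore
\begin{equation}\label{total}
\sum_{j\in\mathcal V}\Delta_j=n ,
\end{equation}
the chord $c$ is of minimum type, and $c'$ is of maximum type. (The extreme orbits are treated in a similar way in \cite[Theorem C]{CGG2}.) Moreover $i(c)$ is the least integer $\ge\kappa T_a-n$, and $(i+\nu)(c')$ is the greatest integer $\le\kappa T_b$.

\medskip\noindent{\it Step 3. $\Delta_a\le1$ and $\Delta_b\le1$.} Label the brake points of $x_a$ so that $c=c_-^{m_a}$. By Lemma \ref{mean} and the last sentence of Step 2, $i(c_+^{m_a})\ge i(c_-^{m_a})$. By \eqref{diff}, $i(c_+^{m'})\ge i(c_-^{m'})$ for all $m'$. If $m'$ divides $m_a$, then $c_-^{m'}$ is of minimum type by Lemma \ref{iter}(i). So $C^*(c_-^{m'})$ is one dimensional, of degree $i(c_-^{m'})$. By Lemma \ref{vis}, $C^*(c_+^{m'})$ is one dimensional too, and its degree is at least $i(c_+^{m'})$. Lemma \ref{jump} gives $\Delta_a\le1$.

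Similarly, label the brake points of $x_b$ so that $c'=c_+^{m_b}$. Then $(i+\nu)(c_+^{m'})\ge(i+\nu)(c_-^{m'})$ for $m'=m_b$, and hence for all $m'$. If $m'$ divides $m_b$, then $C^*(c_+^{m'})$ is one dimensional of degree $(i+\nu)(c_+^{m'})-1$. The space $C^*(c_-^{m'})$ is one dimensional of degree at most $(i+\nu)(c_-^{m'})-1$. Lemma \ref{jump} gives $\Delta_b\le1$.

\begin{proof}[Proof of Theorem \ref{thmA}]
If ${}^\#\mathcal V\le2$, then $\mathcal V=\{a,b\}$, and \eqref{total} and Step 3 give $n\le{}^\#\mathcal V$. So $r\ge{}^\#\mathcal V\ge\min\{n,3\}$ in all cases.

Now assume that no multiplier is a root of unity of even order. Let $j\in\mathcal V$ and write $m_j=2^sq$ with $q$ odd. By Lemma \ref{iter}(ii), for $m'\in\{q,2q,\dots,m_j\}$ the groups $C^{*+i(c_{j,\pm}^{m'})}(c_{j,\pm}^{m'})$ do not depend on $m'$. For $m'=q$ they do not depend on the sign either. By Lemma \ref{vis} they are one dimensional, so
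$$k_+(m')-k_-(m')=i(c_{j,+}^{m'})-i(c_{j,-}^{m'}).$$
By \eqref{diff} we can label the brake points so that this is nonnegative for all $m'$. Lemma \ref{jump} gives $\Delta_j\le1$, and \eqref{total} gives $r\ge{}^\#\mathcal V\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Since $\Sg=-\Sg$, the map $u\mapsto-u$ preserves $\psi_T$, and $C^*(-c)\cong C^*(c)$ for every chord. Let $j\in\mathcal V$. The orbit $-x_j$ also has a visible iterate of length $T_j$, so $x_j$ is symmetric by Lemma \ref{vis}. Then $-x_j(0)$ is a point of $x_j(\R)\cap L_0$ different from $x_j(0)$, so it is $x_j(\tau_j)$. Thus $-c_{j,+}^{m}=c_{j,-}^{m}$. The two degrees in Lemma \ref{vis} are therefore equal, and $\Delta_j=1$.

By \eqref{total}, $\mathcal V$ consists of exactly $n$ orbits, all symmetric. Hence $r\ge n+2\mathfrak A(\Sg)$. If all brake orbits are nondegenerate, then $\nu(c)=1$ for every chord, so every pair $(j,m)$ is visible by Lemma \ref{shift}. Then $r={}^\#\mathcal V=n$.
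\end{proof}

\begin{remark}\label{obstacle}
Consider $g(t,z)=t^3-t|z|^2$ on $\R\times\R^k$, with the involution $z\mapsto-z$. Its critical groups have a basis in degrees $1$ and $k$, while those of its restriction to the fixed line vanish. If $x$ has the multiplier $-1$, nothing above prevents $g_{c_+^2}$ from having this form while $C^*(c_-^2)=0$. The jump of $D$ could then be $k$. This is why we need a hypothesis in the second part of Theorem \ref{thmA}.
\end{remark}

\section{A Hamiltonian with exactly one closed orbit}

The notation of this section is independent of Sections 2--5. Let $d\ge2$, $\T^d=\R^d/2\pi\Z^d$, and let $|\theta|$ be the distance from $\theta\in\T^d$ to $0$. Put
$$\alpha=(1,2^{1/d},\dots,2^{(d-1)/d}).$$
For $k\in\Z^d\setminus\{0\}$, the number $k\cdot\alpha$ is a nonzero algebraic integer of ${\bf Q}(2^{1/d})$ whose conjugates are $O(|k|)$. Hence
\begin{equation}\label{dio}
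|k\cdot\alpha|\ge c\,|k|^{1-d}
\end{equation}
for some $c>0$.

\begin{proposition}\label{model}
There is a function $G\in C^d(\T^d\times\R^d)$, smooth away from $(0,0)$, such that:

{\rm(i)} $G(-\theta,y)=G(\theta,y)$, and $G(\theta,y)=\alpha\cdot y$ for large $|y|$;

{\rm(ii)} $(0,0)$ is a rest point of $\dot\theta=\partial_yG$, $\dot y=-\partial_\theta G$, and this system has no other periodic solution, constant or not.
\end{proposition}

We fix the exponents
$$b=d-\tfrac12,\qquad a=1+\tfrac1{2d},\qquad\text{so that}\qquad 1<b<d,\quad a>1,\quad a+b-da=\tfrac1{2d}.$$

Since $b<d$, the function $|\theta|^{-b}$ is locally integrable on $\R^d$. Choose a smooth positive radially non-increasing function $\Phi$ on $\R^d$ which equals $|\theta|^{-b}$ for $|\theta|\ge1$ and has the same integral as $|\theta|^{-b}$ over the unit ball. To obtain it, flatten $|\theta|^{-b}$ near $0$ and add a suitable multiple of a radial bump function. Let $w_0$ be a smooth positive even function on $\T^d\setminus\{0\}$ equal to $|\theta|^{-b}$ for $|\theta|\le1$. For $0<r<1$ put
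$$w_r(\theta)=r^{-b}\Phi(\theta/r)\quad\text{if }|\theta|\le1,\qquad w_r(\theta)=w_0(\theta)\quad\text{otherwise}.$$
Then $w_r=w_0$ for $|\theta|\ge r$, the mean $\bar w$ of $w_r$ is independent of $r$, and $r^bw_r$ is non-decreasing in $r$.

Let $\chi:(0,\infty)\to[0,1]$ be smooth, equal to $1$ on $(0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For small $\kappa>0$ define
$$W(\theta,r)=1+\kappa\chi(r)\big(w_r(\theta)-\bar w\big),\qquad r>0.$$
This function is even in $\theta$ and has mean $1$. We have
$$bW+r\partial_rW\ge b(1-\kappa\bar w)+\kappa r\chi'(r)(w_r-\bar w),$$
and the last term is $O(\kappa)$ uniformly. For $r\le\frac14$, the function $r\partial_rW$ is $O(r^{-b})$ and is supported in $|\theta|\le r$, where $W$ is at least a constant times $r^{-b}$. So we can fix $\kappa$ such that
\begin{equation}\label{Wb}
\kappa\bar w\le\tfrac12,\qquad W\ge\tfrac12,\qquad -b\le\frac{r\partial_rW}{W}\le C .
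\end{equation}

By \eqref{dio} there is a unique smooth function $v(\theta,r)$ of mean zero in $\theta$ with
\begin{equation}\label{coh}
\alpha\cdot\partial_\theta v=W-1 .
\end{equation}
It is odd in $\theta$ and vanishes for $r\ge\frac12$.

\begin{lemma}\label{small}
For every multi-index $\beta$ and every $l\ge0$,
$$|\partial_\theta^\beta(r\partial_r)^lv|\le C_{\beta,l}\,r^{1-b-|\beta|}\log(2/r),\qquad 0<r\le\tfrac12 .$$
\end{lemma}

\begin{proof}
We use the classical separation of small divisors (cf.\ \cite{Ru}). By \eqref{dio}, the $O(R^d)$ numbers $k\cdot\alpha$ with $|k|\le R$, which include $0$, are at mutual distance at least $c(2R)^{1-d}$. Therefore
\begin{equation}\label{sd}
\sum_{0<|k|\le R}|k\cdot\alpha|^{-1}\le CR^{d-1}\log(2R),\qquad R\ge1 .
\end{equation}
It suffices to treat $r\le\frac14$. For $l\ge1$ we have $(r\partial_r)^lW=r^{-b}\Phi_l(\theta/r)$, with $\Phi_l$ smooth and supported in the unit ball. So its Fourier coefficients are $O(r^{d-b}(1+r|k|)^{-p})$ for every $p$, and the one with $k=0$ vanishes. Apply \eqref{sd} to the range $|k|\le1/r$ and to the ranges $2^{j-1}/r<|k|\le2^j/r$, $j\ge1$. For large $p$ this gives
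$$|\partial_\theta^\beta(r\partial_r)^lv|\le C\sum_{j\ge0}r^{d-b}2^{-jp}(2^j/r)^{|\beta|+d-1}\log(2^{j+1}/r)\le C r^{1-b-|\beta|}\log(2/r).$$
The case $l=0$ follows by integrating $\partial_rv$ from $r$ to $\frac12$, since $b>1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Write $\theta'=(\theta_2,\dots,\theta_d)$, $y'=(y_2,\dots,y_d)$ and $e=\alpha\cdot y$. Then $(e,y')$ are linear coordinates on $\R^d$. Put
$$V(\theta,r)=r^{a+b-1}\partial_{\theta'}v .$$
By Lemma \ref{small} and $a>1$,
\begin{equation}\label{Vb}
r^{|\beta|}\partial_\theta^\beta(r\partial_r)^lV\ \text{ is bounded on }\T^d\times(0,\infty)\text{ for all }\beta,l .
\end{equation}

\noindent{\it Step 1. Definition of $G$.} For a small constant $\delta>0$ set
$$g=\frac{e}{\delta r^{a+b}W(\theta,r)},\qquad z=\frac{y'}r-\delta gV(\theta,r),\qquad F(\theta,y,r)=g^2+|z|^2 .$$
By \eqref{Wb}, $r\partial_rg=-Bg$ with $a\le B\le a+b+C$. By \eqref{Vb}, $r\partial_rz=-z+O(\delta|g|)$. So we can fix $\delta$ such that
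\begin{equation}\label{mono}
r\partial_rF=-2Bg^2-2|z|^2+O(\delta|g||z|)\le-F .
\end{equation}
If $y\ne0$, then $F>0$, and $F$ decreases from $+\infty$ to $0$ as $r$ runs through $(0,\infty)$. Hence $F=1$ has a unique solution $r(\theta,y)$, which is smooth. It tends to $0$ as $y\to0$, uniformly in $\theta$, and it exceeds $\frac12$ for large $|y|$. Define
$$G(\theta,y)=\frac{e}{W(\theta,r(\theta,y))}\quad(y\ne0),\qquad G(\theta,0)=0 .$$
Since $W$ and $V$ are even in $\theta$, (i) holds.

\medskip\noindent{\it Step 2. Regularity.} Put $r(\theta,0)=0$. On the open set where $r(\theta,y)<\min\{|\theta|,\frac14\}$ we have
\begin{equation}\label{outer}
G=\varrho(\theta)\,e,\qquad \varrho=\frac1{1+\kappa(w_0-\bar w)} .
\end{equation}
This set contains every point $(\theta,0)$ with $\theta\ne0$. So $G$ is smooth away from $(0,0)$. We claim that $G$ and its derivatives of order at most $d$ tend to $0$ at $(0,0)$. It then follows that $G\in C^d$ and that $(0,0)$ is a rest point. Take a point near $(0,0)$, and let $s$ be the value of $r(\theta,y)$ there.

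Suppose first that $|\theta|>s$. Then \eqref{outer} holds nearby, and $\partial^\beta\varrho=O(|\theta|^{b-|\beta|})$. Since $|g|\le1$, we have $|e|\le Cs^{a+b}|\theta|^{-b}\le C|\theta|^a$. So the derivatives of order at most $d$ are $O(|\theta|^{b-d+1}+|\theta|^{a+b-d})$, and both exponents are positive.

Suppose next that $|\theta|\le s$. Substitute
$$\theta=s\tilde\theta,\qquad e=s^a\tilde e,\qquad y'=s\tilde y',\qquad r=s\tilde r .$$
Then $\tilde W:=s^bW=\kappa\tilde r^{-b}\Phi(\tilde\theta/\tilde r)+s^b(1-\kappa\bar w)$, and
$$g=\frac{\tilde e}{\delta\tilde r^{a+b}\tilde W},\qquad z=\frac{\tilde y'}{\tilde r}-\delta gV(s\tilde\theta,s\tilde r),\qquad G=s^{a+b}\frac{\tilde e}{\tilde W}.$$
At our point $\tilde r=1$ and $|\tilde\theta|\le1$, the function $\tilde W$ is bounded above and below, and $\tilde e$, $\tilde y'$ are bounded because $F=1$. By \eqref{Vb}, each derivative of $F$ in the new variables is bounded there independently of $s$. By \eqref{mono}, $\partial_{\tilde r}F\le-1$. So each derivative of the implicit function $\tilde r$, and hence of $\tilde e/\tilde W$, is bounded independently of $s$. On returning to the old variables, each differentiation costs at most a factor $s^{-a}$. Thus the derivatives of $G$ of order at most $d$ are $O(s^{a+b-da})=O(s^{1/(2d)})$. The claim is proved.

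\medskip\noindent{\it Step 3. Periodic solutions.} The torus $\{y=0\}$ is invariant, and on it $\dot\theta=\varrho(\theta)\alpha$, where $\varrho(0)=0$ and $\varrho>0$ elsewhere. As $\alpha$ is irrational, the only periodic solution on this torus is the rest point.

For $Y\in\R^d\setminus\{0\}$ define $R(Y)>0$ and $\mathcal S(\theta,Y)$ by
$$\frac{(\alpha\cdot Y)^2}{\delta^2R^{2a+2b}}+\frac{|Y'|^2}{R^2}=1,\qquad \mathcal S(\theta,Y)=(\alpha\cdot Y)\,v(\theta,R(Y)).$$
By \eqref{coh}, the relation $y=Y+\partial_\theta\mathcal S(\theta,Y)$ means
$$e=(\alpha\cdot Y)\,W(\theta,R),\qquad y'=Y'+(\alpha\cdot Y)\,\partial_{\theta'}v(\theta,R).$$
In that case, at $r=R$ we have $g=(\alpha\cdot Y)/(\delta R^{a+b})$ and $z=Y'/R$. So $F=1$, $y\ne0$ and $r(\theta,y)=R(Y)$. Conversely, given $(\theta,y)$ with $y\ne0$, the relation holds for the vector $Y$ defined by $\alpha\cdot Y=G$ and $Y'=rz$, with $r=r(\theta,y)$. Hence $(\theta,Y)$ are smooth coordinates on $\{y\ne0\}$, and
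$$G\big(\theta,Y+\partial_\theta\mathcal S(\theta,Y)\big)=\alpha\cdot Y .$$
Differentiating this identity in $\theta$ shows that $Y$ is constant along solutions. Differentiating it in $Y$ shows that $\frac d{dt}(\theta+\partial_Y\mathcal S)=\alpha$. A solution with period $T>0$ in $\{y\ne0\}$ would therefore give $T\alpha\in2\pi\Z^d$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

Let $d=n-1$. Write $x=(p,q)$ and $z_j=q_j+\ii\,p_j=\sqrt{2I_j}\,e^{-\ii\,\phi_j}$. Then $N$ is complex conjugation, and $\dot x=JH'(x)$ reads $\dot\phi=\partial_IH$, $\dot I=-\partial_\phi H$. Put $K=I_1+\dots+I_n$. Where all $z_j\ne0$, put
$$\theta_j=\phi_j-\phi_n,\qquad y_j=I_j/K\qquad(1\le j\le d).$$
The variables $(\theta,\phi_n;I_1,\dots,I_d,K)$ are canonical, and $y$ ranges over an open simplex.

Choose distinct points $y^1,\dots,y^s$ in this simplex. With $G$ from Proposition \ref{model}, set $G_0=G-\alpha\cdot y$ and
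$$\mathcal G(\theta,y)=\alpha\cdot y+\sum_{l=1}^s\lambda\,G_0\Big(\theta,\frac{y-y^l}\lambda\Big).$$
Here $\lambda>0$ is so small that the $l$-th summand is supported in $\T^d\times B_l$, where the $B_l$ are disjoint closed balls in the open simplex. Outside these sets the flow of $\mathcal G$ is $\dot\theta=\alpha$, $\dot y=0$. So each $\T^d\times B_l$ is invariant, and on it the flow is conjugate to part of that of $G$ by $y\mapsto(y-y^l)/\lambda$. Hence the only periodic solutions for $\mathcal G$ are the rest points $(0,y^l)$.

For a small transcendental $\varepsilon>0$ define
$$H=K\big(1+\varepsilon\,\mathcal G(\theta,y)\big).$$
Near the set $\{z_1\cdots z_n=0\}\setminus\{0\}$ this is the quadratic function $\sum_j\omega_jI_j$, where $\omega_j=1+\varepsilon\alpha_j$ for $j\le d$ and $\omega_n=1$. So $H$ extends to a function of class $C^{n-1}$ on $\R^{2n}\setminus\{0\}$, homogeneous of degree two. It is even, and it is $N$-invariant because $\mathcal G$ is even in $\theta$. As $\varepsilon\to0$ it tends to $K=\frac12|x|^2$ in $C^{n-1}$ near the unit sphere. Since $n-1\ge2$, the Hessian $H''$ is positive definite for small $\varepsilon$. Thus $\Sg=H^{-1}(1)$ belongs to $\Hs$, is $C^{n-1}$-close to a round sphere, and has $j_\Sg^2=H$.

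The set $\{z_1\cdots z_n=0\}$ is invariant, and the flow on it is linear with frequencies $\omega_j$. The numbers $\alpha_1,\dots,\alpha_d,0$ are distinct and algebraic, so the ratios $\omega_i/\omega_j$, $i\ne j$, are irrational. The closed characteristics in this set are therefore the $n$ circles in the coordinate axes.

On the complement, Hamilton's equations give
$$\dot K=0,\qquad\dot\theta=\varepsilon\,\partial_y\mathcal G,\qquad\dot y=-\varepsilon\,\partial_\theta\mathcal G,\qquad\dot\phi_n=1+\varepsilon(\mathcal G-y\cdot\partial_y\mathcal G).$$
A closed characteristic there must project to one of the rest points $(0,y^l)$. Conversely, $\Sg\cap\{\theta=0,\ y=y^l\}$ is a single circle, on which $\dot\phi_n=1+\varepsilon\alpha\cdot y^l>0$. So it is a closed characteristic. Away from these $s$ circles $\Sg$ is smooth.

We have found exactly $n+s$ closed characteristics. Each has the form $z(t)=e^{-\ii\,\omega t}z(0)$ with $z(0)$ real, so each is a symmetric brake orbit. The proof of Theorem \ref{thmC} is complete. \qed

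\begin{thebibliography}{99}
\bibitem{Br} G. E. Bredon, {\it Introduction to Compact Transformation Groups}, Academic Press, 1972.
\bibitem{CGG1} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.
\bibitem{CGG2} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry, arXiv:2611.17542.
\bibitem{EH} I. Ekeland and H. Hofer, Convex Hamiltonian energy surfaces and their periodic trajectories, {\it Comm. Math. Phys.} 113 (1987), 419--469.
\bibitem{FK} U. Frauenfelder and J. Kang, Real holomorphic curves and invariant global surfaces of section, {\it Proc. London Math. Soc.} 112 (2016), 477--511.
\bibitem{GGP} R. Giamb\`o, F. Giannoni and P. Piccione, Multiple orthogonal geodesic chords and a proof of Seifert's conjecture on brake orbits, arXiv:2002.09687.
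\bibitem{GM} D. Gromoll and W. Meyer, On differentiable functions with isolated critical points, {\it Topology} 8 (1969), 361--369.
\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on three-dimensional strictly convex energy surfaces, {\it Ann. of Math.} 148 (1998), 197--289.
\bibitem{KKK} J. Kim, S. Kim and M. Kwon, Equivariant wrapped Floer homology and symmetric periodic Reeb orbits, arXiv:1811.08099.
\bibitem{LZ1} C. Liu and D. Zhang, Iteration theory of $L$-index and multiplicity of brake orbits, {\it J. Differential Equations} 257 (2014), 1194--1245. Numbering refers to arXiv:0908.0021.
\bibitem{LZ2} C. Liu and D. Zhang, Seifert conjecture in the even convex case, {\it Comm. Pure Appl. Math.} 67 (2014), 1563--1604.
\bibitem{LX} P. Liu and D. Xie, Multiplicity of brake Reeb orbits on real prequantization bundles, arXiv:2610.29917.
\bibitem{Lo} Y. Long, {\it Index Theory for Symplectic Paths with Applications}, Birkh\"auser, 2002.
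\bibitem{LZZ} Y. Long, D. Zhang and C. Zhu, Multiple brake orbits in bounded convex symmetric domains, {\it Adv. Math.} 203 (2006), 568--635.
\bibitem{LZh} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$, {\it Ann. of Math.} 155 (2002), 317--368.
\bibitem{MW} J. Mawhin and M. Willem, {\it Critical Point Theory and Hamiltonian Systems}, Springer, 1989.
\bibitem{Ox} J. C. Oxtoby, Stepanoff flows on the torus, {\it Proc. Amer. Math. Soc.} 4 (1953), 982--987.
\bibitem{Ra} P. H. Rabinowitz, On the existence of periodic solutions for a class of symmetric Hamiltonian systems, {\it Nonlinear Anal.} 11 (1987), 599--611.
\bibitem{Ru} H. R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, {\it Lecture Notes in Physics} 38, Springer, 1975, 598--624.
\bibitem{Se} H. Seifert, Periodische Bewegungen mechanischer Systeme, {\it Math. Z.} 51 (1948), 197--216.
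\bibitem{Sh} E. Shelukhin, On the Hofer--Zehnder conjecture, {\it Ann. of Math.} 195 (2022), 775--839.
\bibitem{Sz} A. Szulkin, An index theory and existence of multiple brake orbits for star-shaped Hamiltonian systems, {\it Math. Ann.} 283 (1989), 241--255.
\bibitem{ZL} D. Zhang and C. Liu, Multiple brake orbits on compact convex symmetric reversible hypersurfaces in $\R^{2n}$, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 531--554.
\end{thebibliography}

\end{document}
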